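# Bulk universality for the one-dimensional long-range Riesz gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ particles on the line with repulsion $|x|^{-s}$, $0<s<1$, in a $C^2$ confining potential at any positive temperature. We prove that the local statistics in the bulk converge, both at a fixed position and at a fixed label, with polynomial rates. The limit depends on the potential only through the local density. The proof adapts an idea of Guillin, Le Bris and Monmarché: ordered particles interact convexly, so systems of different sizes can be coupled and shown to form a Cauchy sequence.

## 1. Introduction

### 1.1 The problem

Fix $0<s<1$ and put $g(x)=|x|^{-s}$. Let $\beta>0$, and let $V\in C^2(\mathbb R)$ satisfy $\liminf_{|x|\to\infty}V(x)/\log|x|>0$. For large $N$, the *confined Riesz gas* $\lambda_1<\dots<\lambda_N$ has density proportional to
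$$\exp\Big(-\beta N^{-s}\Big[\sum_{i<j}g(\lambda_i-\lambda_j)+N\sum_iV(\lambda_i)\Big]\Big).$$

The equilibrium measure $\mu$ minimises $\frac12\iint g(x-y)\,d\mu\,d\mu+\int V d\mu$ among probability measures. By Frostman's theorem its support $\Sigma$ is compact, and for some constant $c_V$,
$$g*\mu+V\le c_V\ \text{ on }\Sigma,\qquad g*\mu+V\ge c_V\ \text{ a.e. on }\mathbb R.\tag{1.1}$$
By Lemma 2.1 below, $\mu$ has a bounded density $\rho$, which is $C^1$ in the interior of $\Sigma$. The *bulk* is $\mathcal B=\{E\in\operatorname{int}\Sigma:\rho(E)>0\}$. The universality problem asks whether the configuration seen at scale $1/N$ near $E\in\mathcal B$ has a limit, and whether this limit depends on $V$ only through $\rho(E)$.

The candidate limit comes from the *circular gas* at inverse temperature $b$. This consists of $N$ points on $\mathbb R/N\mathbb Z$ with density proportional to $\exp(-b\sum_{i<j}g^{\rm per}_N(y_i-y_j))$, where $g^{\rm per}_N$ is the mean-zero $N$-periodisation of $g$. We label the points cyclically and lift them to an increasing sequence with $y_{i+N}=y_i+N$.

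### 1.2 Previous results

* **Log gases.** For the logarithmic interaction, universality is known; see [BEY, EY, LSY] and the recent [BH].
* **The circular Riesz gas.** Boursier proved near-optimal rigidity [B1]. She also proved convergence to a stationary point process of intensity one [B2, Theorems 3 and 4]. We call this process $\mathcal R_b$; in her normalisation it is $\mathrm{Riesz}_{s,b/2}$. Her rate is $N^{-s^2/4+\varepsilon}$, for up to $N^{s/2}/32$ consecutive gaps.
* **The confined gas at a point.** Peilen and Serfaty [PS] proved local laws for regular one-cut potentials. They deduced that the local point process converges along subsequences.
* **The confined gas on average.** Leblé and Serfaty [LS] showed that the local process, averaged over a macroscopic range of positions, concentrates on minimisers of a free energy. Huesmann and Müller [HM] proved that the minimiser is unique, and asked whether it is Boursier's process.

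To my knowledge, convergence at a fixed position or a fixed label was not known for any confining potential, even $V(x)=x^2$.

### 1.3 Results

Let $\mathcal G_b$ be the law of the gap sequence $(d_i)_{i\in\mathbb Z}$ under the Palm measure of $\mathcal R_b$. Below, $\varepsilon>0$ is arbitrary.

**Theorem 1 (fixed position).** *Let $E\in\mathcal B$ and $b=\beta\rho(E)^s$. The point process $\sum_i\delta_{N\rho(E)(\lambda_i-E)}$ converges in law to $\mathcal R_b$. For each $n$, its $n$-point correlation function $p_n^N$ converges locally uniformly to the correlation function $p_n$ of $\mathcal R_b$. For Lipschitz $F$ with compact support,*
$$\int F\,(p_n^N-p_n)=O\big(N^{-\frac{s(1-s)}{4-2s}+\varepsilon}\big).$$

**Theorem 2 (fixed label).** *Let $\gamma_k$ satisfy $\mu((-\infty,\gamma_k])=k/N$, and put $b=\beta\rho(\gamma_k)^s$. Uniformly for $\gamma_k$ in a compact subset of $\mathcal B$, for $n\le N^{1/(2-s)}/8$, and for bounded Lipschitz $F$,*
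$$\Big|\mathbb EF\Big(\big(N\rho(\gamma_k)(\lambda_{k+j}-\lambda_{k+j-1})\big)_{j=1}^n\Big)-\mathbb E_{\mathcal G_b}F(d_1,\dots,d_n)\Big|\le CN^{-\frac{1-s}{2-s}+\varepsilon}\Big(\|F\|_\infty+\sum_j\|\partial_jF\|_\infty\Big).$$

**Theorem 3 (rate on the circle).** *For $b>0$, $n\le N/20$ and Lipschitz $F$,*
$$\big|\mathbb EF(y_1-y_0,\dots,y_n-y_{n-1})-\mathbb E_{\mathcal G_b}F(d_1,\dots,d_n)\big|\le CN^{-1+s/2+\varepsilon}\sum_j\|\partial_jF\|_\infty .$$

Theorems 1 and 2 require no convexity of $V$, no connectedness of $\Sigma$, and no regularity at the edges. Theorem 1 also identifies the limit in the averaged result of [LS, HM] as Boursier's process, at almost every bulk point. Theorem 3 improves both the rate and the range of [B2] for every $s\in(0,1)$. I do not claim that the rates are optimal.

### 1.4 Method

Guillin, Le Bris and Monmarché [GLM] prove mean-field limits in dimension one as follows. The particles stay ordered, so the singular force is monotone. Coupling systems of different sizes then gives a Cauchy estimate, with no prior knowledge of the limit. We apply this idea to the microscopic gaps at equilibrium.

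Monotonicity alone controls only a spatial average of the gap differences. The main new step, Theorem 3.1, controls each individual gap by making the coupling stationary in time.

Several other ideas are borrowed. Freezing the particles outside a window comes from [BEY, EY]. Treating the difference of two coupled diffusions as a solution of a nonlocal heat equation comes from [BEYY, LSY]. Section 2 is in the spirit of Lieb's maximum principle argument for minimisers (see [S, §5.3]) and of Thoma's work on Coulomb gases [T]. Section 6 uses a Mermin–Wagner argument as in [FP].

### 1.5 Notation

The large parameter is $L$. Whenever $N$ also appears, $L$ lies between two fixed positive powers of $N$.

* $A\lesssim B$ means that, for every $\varepsilon>0$, $A\le L^\varepsilon B$ for large $L$.
* For a random variable $\xi$, $\xi\prec B$ means $\|\xi\|_{L^p}\lesssim B$ for every $p<\infty$.
* An event is *overwhelming* if its complement has probability $O(L^{-D})$ for every $D$.

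All such bounds are uniform in particle labels. The maximum of polynomially many variables that are $\prec1$ is again $\prec1$. Also, if $\xi\prec1$ and $\zeta\prec L^C$, then splitting on $\{|\xi|\le L^\varepsilon\}$ gives
$$\mathbb E|\xi\zeta|\lesssim\mathbb E|\zeta|+L^{-D}\quad\text{for every }D.\tag{1.2}$$

## 2. Rigidity from a maximum principle

We may assume $V\ge0$. Put $g_r(x)=(x^2+r^2)^{-s/2}$, and let $\kappa_r(x)=c_sr^{1-s}(x^2+r^2)^{s/2-1}$ be normalised to have integral one. Then
$$g*\kappa_r=g_r.\tag{2.1}$$
To check this, scale to $r=1$ and substitute $x=\tan\phi$, $y=\tan t$ in $\int g(x-y)\kappa_1(y)dy$. The result is $c_s\cos^s\phi\int_0^\pi|\sin t|^{-s}dt=\cos^s\phi$.

We will use that $g-g_r$ is nonnegative and integrable, is at least $cg$ on $[-r,r]$, and is $O(r^2)$ away from $0$.

**Lemma 2.1.** *The measure $\mu$ has a bounded density, which is $C^1$ in $\operatorname{int}\Sigma$. Moreover $g*\mu+V\ge c_V$ everywhere, with equality on $\Sigma$.*

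*Proof.* Let $U=g*\mu\ge0$ and $x\in\Sigma$. By (1.1), $U(x)-U(x+z)\le C\min(|z|,1)$ for a.e. $z$. Integrating against $\kappa_r$ gives $((g-g_r)*\mu)(x)\le Cr^{1-s}$, so $\mu([x-r,x+r])\le Cr$. Hence $\rho$ is bounded and $U$ is continuous, which gives the last assertion.

We also have $\rho=c(-\Delta)^{(1-s)/2}U$. Near a point of $\operatorname{int}\Sigma$, write $U$ as a $C_c^2$ function plus a bounded function vanishing near that point. The formula $\rho(x)=c\int(U(x)-U(x+z))|z|^{s-2}dz$ then shows that $\rho$ is $C^1$ there. ∎

**Lemma 2.2.** *Let $\sigma^\pm$ be finite positive measures with compact support. Suppose that $\sigma^-$ has a bounded density and larger mass than $\sigma^+$. Then $u=g*(\sigma^+-\sigma^-)$ attains its minimum at a point of $\operatorname{supp}\sigma^-$.*

*Proof.* The function $u$ is lower semicontinuous, tends to $0$ at infinity, and is negative near infinity. It therefore has a negative minimum, say at $z$. Since $u-u(z)$ is nonnegative, and bounded away from $0$ near infinity,
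$$(u*\kappa_r)(z)-u(z)\ge cr^{1-s}\qquad(r\le1).$$
By (2.1), the left side is at most $((g-g_r)*\sigma^-)(z)$. If $z\notin\operatorname{supp}\sigma^-$, this is $O(r^2)$, a contradiction. ∎

For the rest of this section, label the particles exchangeably and put
$$x_i=N\lambda_i,\qquad X=\sum_i\delta_{x_i},\qquad m(dx)=\rho(x/N)\,dx,\qquad W(x)=N^{1-s}V(x/N).$$
Given the other particles, $x_i$ has density proportional to $e^{-\beta\Psi_i}$, where $\Psi_i=W+\sum_{j\ne i}g(\cdot-x_j)$. Define
$$M=1+\max_i\big(\Psi_i(x_i)-\min\Psi_i\big).$$

**Lemma 2.3.** *We have $\mathbb Ee^{\beta M/2}\le N^C$ and $\mathbb E\sum_{i<j}g(x_i-x_j)\le CN^{2-s}$.*

*Proof.* Averaging $\Psi_i$ over $[0,N]$ gives $\min\Psi_i\le C_0N^{1-s}$. All terms of $\Psi_i$ are nonnegative. So a minimiser lies in $[-CN,CN]$, at distance at least $(C_0N)^{-1/s}$ from every $x_j$ with $j\neq i$. Thus $\Psi_i\le\min\Psi_i+1$ on an interval of length $N^{-C}$, and
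$$\int e^{-\beta(\Psi_i-\min\Psi_i)}\ge cN^{-C}.$$
On the other hand, for large $N$,
$$\int e^{-\beta(\Psi_i-\min\Psi_i)/2}\le N\int e^{-\beta N^{1-s}(V-C_0)_+/2}\le CN.$$
Taking the ratio and summing over $i$ proves the first bound. The second follows from $\sum_{j\ne i}g(x_i-x_j)\le C_0N^{1-s}+M$. ∎

In particular $M\prec1$. This remains true after conditioning on any event of probability at least $N^{-3}$.

**Proposition 2.4.** *For every configuration of distinct points:*

1. *all gaps are at least $(CM)^{-1/s}$, and every unit interval contains at most $CM$ points;*
2. *$|X(I)-m(I)|\le CM(1+|I|)^s$ for every bounded interval $I$;*
3. *$|X(I)-m(I)|\le CMN^s$ for every half-line $I$.*

*Proof.* Put $h_i=g*(X-\delta_{x_i}-m)$ and $\alpha_i=\min h_i$. By Lemma 2.1, $\Psi_i=h_i+\zeta+\text{const}$, where $\zeta\ge0$ vanishes on $\operatorname{supp}m$. By Lemma 2.2, $h_i$ attains its minimum on $\operatorname{supp}m$. Hence $\min(h_i+\zeta)=\alpha_i$, and so $h_i(x_i)-\alpha_i\le M$. By (2.1) and the boundedness of $\rho$,
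$$\big((h_i-\alpha_i)*\kappa_1\big)(x_i)+\sum_{j\ne i}(g-g_1)(x_i-x_j)\le M+C.\tag{2.2}$$
Both terms on the left are nonnegative. This proves part 1.

Let $\eta$ be a smooth probability density supported in $[-1,1]$, and put $h=g*(X-m)*\eta$. Apply Lemma 2.2 with $\sigma^-=X*\eta$ and $\sigma^+=(1-1/N)\,m*\eta$. It shows that $h+N^{-1}g*m*\eta$ attains its maximum at a point $z$ within distance $1$ of some $x_i$.

We have $0\le N^{-1}g*m*\eta\le C$ and $\eta(z-\cdot)\le C\kappa_1(x_i-\cdot)$. Therefore (2.2) gives
$$\sup h\le(h_i*\eta)(z)+C\le\alpha_i+CM.$$
Also $h\ge h_i*\eta\ge\alpha_i$ everywhere. Since $h$ tends to $0$ at infinity, $\|h\|_\infty\le CM$.

For $I=[p,q]$, Fourier transformation gives $\mathbf 1_I=g*k_I$, where
$$k_I(x)=c\big(\operatorname{sgn}(x-p)|x-p|^{s-1}-\operatorname{sgn}(x-q)|x-q|^{s-1}\big),\qquad\|k_I\|_1=C|I|^s.$$
Hence $|((X-m)*\eta)(I)|=|\int k_Ih|\le CM|I|^s$. By part 1, removing $\eta$ costs at most $CM$. This proves part 2.

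Finally, apply part 2 to an interval of length $CN$ containing $\operatorname{supp}m$. At most $CMN^s$ particles lie outside it, and part 3 follows. ∎

## 3. The comparison theorem

Let $b>0$ and $0<\theta\le s$. An *$L$-window with parameters $(b,\theta)$* consists of random points $x_{-L}<\dots<x_L$ and a random vector $\omega$ of frozen particles. The vector $\omega$ takes values in an open subset of a Euclidean space and has $x_{\pm L}$ among its coordinates. We require the following as $L\to\infty$.

**(W0)** Given $\omega$, the vector $(x_i)_{|i|<L}$ has density proportional to $e^{-bH}$ on the ordered simplex in $(x_{-L},x_L)$. Here
$$H=\sum_{-L\le i<j\le L}g(x_i-x_j)+\Phi(\omega,x),$$
and $\Phi$ is jointly $C^2$ up to the boundary of the simplex.

**(W1)** $x_j-x_i-(j-i)\prec|j-i|^\theta$.

**(W2)** $(x_{i+1}-x_i)^{-1}\prec1$.

**(W3)** $\partial_i\Phi\prec1$ for $|i|<L$, and
$$\partial_i\Phi-\big[g(L-i)-g(L+i)\big]\prec L^{\theta-1-s}\qquad\text{for }|i|\le L/2.$$

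**Theorem 3.1.** *Any two $L$-windows $x$ and $y$ with the same parameters can be coupled so that*
$$\max_{|i|\le L/4}\big\|(x_{i+1}-x_i)-(y_{i+1}-y_i)\big\|_{L^2}\lesssim\delta:=L^{\theta-1}.$$
*The bound is uniform over families in which (W1)–(W3) hold uniformly.*

### Step 1: a stationary synchronous coupling

Fix $\omega$ and consider the diffusion
$$dx_i=-\partial_iH\,dt+\sqrt{2/b}\,dB_i,\qquad|i|<L.$$
Let $d$ be the smallest gap, and let $x^\circ$ be the equally spaced configuration with the same endpoints. A pair at distance $t$ in $x$ and $t^\circ$ in $x^\circ$ contributes $g'(t)(t-t^\circ)$ to $\nabla H\cdot(x-x^\circ)$. Each contribution is bounded below, and that of the smallest gap is at least $cd^{-1-s}-C$. Hence
$$|\nabla H|\ge cd^{-1-s}-C,\qquad|\Delta H|\le C(1+d^{-2-s}),$$
with constants depending on $\omega$ and $L$.

Since $2+2s>2+s$, the function $b^{-1}\Delta H-|\nabla H|^2$ is bounded above. So $H$ is a Lyapunov function and the diffusion never leaves the open simplex, as in [GLM, §2.1]. A non-explosive gradient diffusion preserves its Gibbs law.

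Start the two windows from their given laws and drive them by the same Brownian motions. Put
$$w_i=(x_i-x_{-L})-(y_i-y_{-L}).$$
The noise cancels, so $w$ is $C^1$ in time and
$$\dot w_i=-\partial_iH(x)+\partial_i\tilde H(y)\qquad(|i|<L),\tag{3.1}$$
where $\tilde H$ is the energy of the second window.

Now average the joint law of the two paths, including the frozen data, over time shifts in $[0,T]$. Both marginals are independent of $T$, so these averages are tight. Any limit point as $T\to\infty$ is stationary and has the same marginals. It satisfies (3.1), whose integrated form is a closed condition on paths. We work with this stationary coupling from now on.

### Step 2: the equation for the difference

Both systems are ordered, so $x_i-x_j$ and $y_i-y_j$ have the same sign. Therefore
$$g'(x_i-x_j)-g'(y_i-y_j)=c_{ij}(w_i-w_j),\qquad c_{ij}=\int_0^1g''\big(t(x_i-x_j)+(1-t)(y_i-y_j)\big)dt>0.$$
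This positivity is the monotonicity used in [GLM].

Put $a_h=g''(h)=s(s+1)|h|^{-2-s}$. Extend $w$ to $\mathbb Z$ by its values at $\pm L$, and set $c_{ij}=a_{i-j}$ if $|i|>L$ or $|j|>L$. By (W1), (W2) and the mean value theorem,
$$w_i-w_j\prec|i-j|^\theta,\qquad c_{ij}-a_{i-j}\prec|i-j|^{\theta-3-s}.\tag{3.2}$$
As $\theta\le s<1$, there is a single random variable $\Xi\prec1$ such that, for all $i\neq j$,
$$|c_{ij}-a_{i-j}|\le\Xi|i-j|^{-3},\qquad c_{ij}\le\Xi|i-j|^{-2-s},\qquad c_{i,i+1}^{-1}\le\Xi.\tag{3.3}$$
By (1.2), factors of $\Xi$ may be dropped inside the expectations below. The resulting errors $L^{-D}$ are absorbed by the terms containing $\delta$.

Define $f$ on $\mathbb Z$ by
$$\dot w_i=\sum_{j\ne i}c_{ij}(w_j-w_i)+f_i.\tag{3.4}$$
By (3.1), (3.2) and (W3),
$$f_i\prec1\ \text{ for all }i,\qquad f_i\prec L^{-s}\delta\ \text{ for }|i|\le L/2.\tag{3.5}$$
Put
$$(\Lambda w)_i=\sum_{j\ne i}a_{i-j}(w_i-w_j),\qquad S_i=\sum_{j\le i<k}(c_{jk}-a_{k-j})(w_k-w_j).$$
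Then $S_i\prec1$, and (3.4) becomes
$$\dot w_i=-(\Lambda w)_i+S_i-S_{i-1}+f_i.\tag{3.6}$$

### Step 3: local norms and a bound on $S$

Fix a small $\tau>0$ and set
$$K=\lceil L^\tau\rceil,\qquad n_0=\Big\lceil\frac2{\tau(1-s)}\Big\rceil,\qquad\sigma=\frac L{16n_0}.$$
For a random sequence $u$, write $(\nabla_hu)_i=u_{i+h}-u_i$ and
$$[u]_p=\Big(\frac1K\sum_{|i-p|\le K}\mathbb Eu_i^2\Big)^{1/2}.$$
Minkowski's inequality gives $[\varphi*u]_p\le\sum_j|\varphi(j)|\,[u]_{p-j}$. For $L/4\le\ell\le L/2$, let
$$e(\ell)=\delta+\max_{|p|\le\ell}[\nabla_1w]_p.$$
By stationarity this does not depend on time. We will prove that, for $L/4+4\sigma\le\ell\le L/2$,
$$e(\ell-4\sigma)\lesssim K^{-(1-s)/2}e(\ell)+K^{1/2}\delta.\tag{3.7}$$

Write $e=e(\ell)$. The sum defining $S_i$ contains $h$ pairs with $k-j=h$. Each satisfies $|w_k-w_j|\le\sum_{|r|<h}|(\nabla_1w)_{i+r}|$. Use this for $h\le\sigma$, and use (3.2) for $h>\sigma$. With (3.3), we obtain
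$$[S]_p\lesssim\sum_{h\le\sigma}h^{-1}e+\sum_{h>\sigma}h^{\theta-2}\lesssim e\qquad(|p|\le\ell-\sigma).\tag{3.8}$$

### Step 4: a bound on long increments

We claim that
$$[\nabla_hw]_p\lesssim|h|^se+|h|\delta\qquad(|p|\le\ell-3\sigma,\ h\ne0).\tag{3.9}$$
For $|h|>\sigma$ this follows from (3.2), so assume $|h|\le\sigma$.

The symbol of $\Lambda$ is $\hat\Lambda(\xi)=2\sum_{h\ge1}a_h(1-\cos h\xi)$, which is positive for $0<|\xi|\le\pi$. The standard expansion of the polylogarithm shows that, for $|\xi|<2\pi$, it equals $c|\xi|^{1+s}$ plus an even analytic function vanishing at $0$, with $c>0$.

Let $\vartheta$ be smooth and even, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. Fix a small $\varepsilon_1>0$, and let $R$ be a power of $2$ comparable to $L^{1-\varepsilon_1}$. On $[-\pi,\pi]$ put
$$\psi_1=1-\vartheta,\qquad\psi_r(\xi)=\vartheta(r\xi/2)-\vartheta(r\xi)\quad(r=2,4,\dots,R).$$
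Together with $\vartheta(R\xi)$, these Fourier multipliers sum to $1$. They give a decomposition $w=\sum_rw^{(r)}+w^{\rm low}$.

On the support of $\psi_r$ we have $\hat\Lambda\ge cr^{-1-s}$ and $|\hat\Lambda^{(k)}|\le C_kr^{k-1-s}$. Let $\varphi_{r,t}$ be the convolution kernel with symbol $\psi_re^{-t\hat\Lambda}$. Integration by parts gives, for $n=0,1,2$ and every $A$,
$$|\nabla_1^n\varphi_{r,t}(j)|\le C_A\,r^{-1-n}e^{-ct/r^{1+s}}(1+|j|/r)^{-A}.\tag{3.10}$$
Duhamel's formula for (3.6) reads
$$w^{(r)}(T)=\varphi_{r,T}*w(0)+\int_0^T\varphi_{r,t}*(f-\nabla_{-1}S)(T-t)\,dt.$$

Take the norm $[\,\cdot\,]_p$ with $|p|\le\ell-2\sigma$, use stationarity, and let $T\to\infty$. The first term disappears. Since $r\le R$, (3.10) shows that the part of the convolution with $|j|>\sigma$ is $O(L^{-D})$. For the remaining part, move $\nabla_{-1}$ onto the kernel and apply (3.5) and (3.8). For $n=0,1$ this gives
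$$[\nabla_1^nw^{(r)}]_p\lesssim r^{1+s}\big(r^{-1-n}e+r^{-n}L^{-s}\delta\big)\le r^{-n}(r^se+r\delta).$$
Consequently, for $|p|\le\ell-3\sigma$,
$$[\nabla_hw^{(r)}]_p\lesssim\min(1,|h|/r)\,(r^se+r\delta).$$
As $0<s<1$, the sum over dyadic $r$ is $\lesssim|h|^se+|h|\delta$.

The kernel producing $\nabla_1w^{\rm low}$ has sum zero and is bounded by $C_AR^{-2}(1+|j|/R)^{-A}$. By (3.2), $\nabla_1w^{\rm low}\prec R^{\theta-1}\le CL^{\varepsilon_1}\delta$. Since $\varepsilon_1$ is arbitrary, (3.9) follows.

### Step 5: the energy estimate

Let $|p|\le\ell-4\sigma$ and $B=\{i:|i-p|\le3K\}$. Take a $K^{-1}$-Lipschitz cutoff $0\le\chi\le1$, supported in $B$ and equal to $1$ for $|i-p|\le2K$. Put
$$u_i=w_i-\frac{\sum_j\chi_j^2w_j}{\sum_j\chi_j^2}.$$
Since $\sum_i\chi_i^2u_i=0$, stationarity gives
$$0=\tfrac12\tfrac d{dt}\mathbb E\sum_i\chi_i^2u_i^2=\mathbb E\sum_i\chi_i^2u_i\dot w_i.$$
Insert (3.4) and use the identity
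$$(u_i-u_j)(\chi_i^2u_i-\chi_j^2u_j)=(\chi_iu_i-\chi_ju_j)^2-(\chi_i-\chi_j)^2u_iu_j.$$
The result is
$$\mathbb E\sum_{i<j}c_{ij}(\chi_iu_i-\chi_ju_j)^2=\mathbb E\sum_{i<j}c_{ij}(\chi_i-\chi_j)^2u_iu_j+\mathbb E\sum_i\chi_i^2u_if_i.\tag{3.11}$$

Every term on the left is nonnegative. We keep only those with $j=i+1$ and $|i-p|\le K$.

For $i\in B$ we have $|u_i|\le K^{-1}\sum_{|h|\le6K}|(\nabla_hw)_i|$. So (3.9) yields
$$\Big(\frac1K\sum_{i\in B}\mathbb Eu_i^2\Big)^{1/2}\lesssim U:=K^se+K\delta.$$
Each nonzero term of the first sum on the right of (3.11) has at least one index in $B$. Call that index $i$ and the other $i+h$, and write $u_{i+h}=u_i+(\nabla_hw)_i$. By Cauchy–Schwarz, (3.3), (3.5) and (3.9),
$$[\nabla_1w]_p^2\lesssim U\sum_{h\ge1}h^{-2-s}\min\Big(1,\frac{h^2}{K^2}\Big)\big(U+h^se+h\delta\big)+UL^{-s}\delta\lesssim K^{-1-s}U^2.$$
The last step uses $s<1$ for $h\le K$ and $s>0$ for $h>K$. Taking square roots proves (3.7).

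### Step 6: iteration

By (3.2), $e(L/2)\lesssim1$. Applying (3.7) $n_0$ times gives
$$e(L/4)\lesssim L^{-1}+K^{1/2}\delta\lesssim K^{1/2}\delta.$$
Thus $\|(\nabla_1w)_i\|_{L^2}\le K^{1/2}e(L/4)\lesssim K\delta$ for $|i|\le L/4$. The coupling does not depend on $\tau$, and $\tau$ is arbitrary. This proves Theorem 3.1. ∎

## 4. Both gases produce windows

### 4.1 The confined gas

Let $E$ range over a compact subset of $\mathcal B$. Put $b=\beta\rho(E)^s$, $z_j=N\rho(E)(\lambda_j-E)$ and $Z=\sum_j\delta_{z_j}$. The density of $z$ is proportional to $e^{-b\mathcal H}$, where
$$\mathcal H=\sum_{i<j}g(z_i-z_j)+\sum_i\tilde W(z_i),\qquad\tilde W(z)=\rho(E)^{-s}N^{1-s}\,V\Big(E+\frac z{N\rho(E)}\Big).$$
The rescaled equilibrium density is $\tilde\rho(z)=\rho\big(E+z/(N\rho(E))\big)/\rho(E)$, so $\tilde\rho(0)=1$. On $[-cN,cN]$ we have $|\tilde\rho'|\le C/N$, and $\tilde W+g*\tilde\rho$ is constant.

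Fix $c_0>0$ and let $N^{c_0}\le L\le N^{1/(2-s)}$. Then $|\tilde\rho-1|\le CL/N\le CL^{s-1}$ on $[-4L,4L]$. So Proposition 2.4 gives
$$\big|Z(I)-|I|\big|\le CM(1+|I|)^s\qquad\text{for all intervals }I\subset[-4L,4L].\tag{4.1}$$

**Lemma 4.1.** *Let $L<k\le N-L$. Let $A$ be an event determined by $\omega=(z_j)_{|j-k|\ge L}$, with $\mathbb P(A)\ge N^{-3}$, on which $z_{k\pm L}\in[-4L,4L]$. Under $\mathbb P(\cdot\mid A)$, the points $x_i=z_{k+i}$ form an $L$-window with parameters $(b,s)$, uniformly in $E$, $k$ and $A$.*

*Proof.* Conditioning on $A$ does not change the law given $\omega$. So (W0) holds with
$$\Phi=\sum_{|i|<L}\phi(x_i),\qquad\phi=\tilde W+\sum_{|j-k|>L}g(\cdot-z_j).$$
We still have $M\prec1$. The separation in Proposition 2.4 gives (W2) and $\phi'(x_i)\prec1$. Applying (4.1) to $(x_i,x_j]$ gives first $x_j-x_i\le C(j-i+M^{1/(1-s)})$, and then (W1).

It remains to prove the second part of (W3). Let $J=[p,q]=[x_{-L},x_L]$. On $J$,
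$$\phi=\text{const}+g*\big(\mathbf 1_{J^c}(Z-\tilde\rho)\big)-g*(\mathbf 1_J\tilde\rho).$$
Let $|i|\le L/2$. On an overwhelming event, $x_i$ is at distance at least $L/4$ from $p$ and $q$. On that event, integration by parts and Proposition 2.4 bound the derivative of the middle term at $x_i$ by
$$CM\int_0^\infty(L+t)^{-2-s}(1+t)^s\,dt\le CM/L.$$
The derivative of the last term, including its sign, is
$$\tilde\rho(q)g(q-x_i)-\tilde\rho(p)g(x_i-p)-\int_Jg(x_i-y)\tilde\rho'(y)\,dy.$$
The integral is $O(L^{1-s}/N)=O(1/L)$. By (W1) and $|\tilde\rho-1|\le CL^{s-1}$, the other two terms equal $g(L-i)-g(L+i)$ up to an error $\prec1/L$. The complementary event is negligible because $\phi'(x_i)\prec1$. ∎

### 4.2 The circular gas

We use Boursier's rigidity theorem [B1, Theorem 1]. For fixed $b$ and sufficiently small $\varepsilon>0$, there are $c,C>0$ such that
$$\mathbb P\big(|y_{i+k}-y_i-k|\ge k^{s/2+\varepsilon}\big)\le C\exp\big(-ck^{\varepsilon/(4s+8)}\big)\qquad(1\le k\le N/2).\tag{4.2}$$

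**Lemma 4.2.** *For $N/10\le L\le N/4$, the points $(y_i)_{|i|\le L}$ form an $L$-window with parameters $(b,s/2)$, and hence also with parameters $(b,s)$.*

*Proof.* Freeze the particles other than $(y_i)_{|i|<L}$. Then (W0) holds, with
$$\partial_i\Phi=\sum_{|j|>L}g'(y_i-y_j).$$
The periodic images of $y_i$ itself cancel in this sum.

For $N^\varepsilon\le k\le N/2$, (4.2) holds with overwhelming probability. Smaller $k$ are handled by monotonicity of $y$, and larger $k$ by periodicity. Since $|y_{i+k}-y_i-k|\le N$, we get $y_j-y_i-(j-i)\prec|j-i|^{s/2}$ for all $i,j\in\mathbb Z$. This includes (W1).

For (W2), define $M$ as in Section 2, now with $\Psi_i=\sum_{j\ne i}g^{\rm per}_N(\cdot-y_j)$, summed over one period. This function has mean zero, and $g^{\rm per}_N\ge-C$. So the proof of Lemma 2.3 applies and gives $M\prec1$. Comparing Fourier coefficients,
$$g^{\rm per}_N-g^{\rm per}_N*\kappa_1=\sum_{n\in\mathbb Z}(g-g_1)(\cdot+nN)-\|g-g_1\|_1/N.$$
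Since $\Psi_i(y_i)-(\Psi_i*\kappa_1)(y_i)\le M$, we obtain $(g-g_1)(y_{i+1}-y_i)\le M+C$. This proves (W2), and also $\partial_i\Phi\prec1$.

Finally, let $|i|\le L/2$. Replacing $y_i-y_j$ by $i-j$ in $\partial_i\Phi$ makes an error
$$\prec\sum_{|j|>L}|i-j|^{s/2-2-s}\lesssim L^{s/2-1-s}.$$
Moreover $\sum_{|j|>L}g'(i-j)=g(L-i)-g(L+i)+O(L^{-1-s})$. This proves (W3). ∎

## 5. The Cauchy argument

For two laws $P,Q$ of gap vectors, put
$$D_n(P,Q)=\inf_{\text{couplings}}\ \max_{|i|\le n}\|d_i-d_i'\|_{L^2}.$$
This is a metric on the laws of $(d_i)_{|i|\le n}$ with finite second moments. For fixed $n$ it is equivalent to the quadratic Wasserstein distance, so it is complete.

**Proof of Theorem 3.** Let $\mathcal C_N$ be the gap law of the circular gas. For $N\le N'\le2N$, apply Lemma 4.2 and Theorem 3.1 with $L=\lfloor N/4\rfloor$. This gives
$$D_n(\mathcal C_N,\mathcal C_{N'})\lesssim N^{s/2-1}\qquad(n\le N/20).$$
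Summing over dyadic scales gives the same bound for all $N'\ge N$. Thus $(\mathcal C_N)$ is Cauchy for every $D_n$, and its limit is shift invariant. By [B2, Theorem 4], the finite-dimensional gap laws converge to those of $\mathcal G_b$, so the limit is $\mathcal G_b$. Hence $D_n(\mathcal C_N,\mathcal G_b)\lesssim N^{s/2-1}$, which implies the theorem. ∎

Now fix $b$, and let $P$ be the gap law of any $L$-window with parameters $(b,s)$. Comparing it with the circular gas of $4L$ particles gives
$$D_{L/5}(P,\mathcal G_b)\lesssim L^{s-1}.\tag{5.1}$$

Combine (5.1) with (W1), (W2) and Chebyshev's inequality. For every small $\varepsilon$ and all large $L$,
$$\mathcal G_b\big(d_0\notin[L^{-\varepsilon}/2,\,2L^\varepsilon]\big)\le L^{s-1}.$$
Since $\varepsilon$ is arbitrary,
$$d_0\text{ and }1/d_0\text{ have finite moments of all orders under }\mathcal G_b.\tag{5.2}$$

**Proof of Theorem 2.** Let $E$ lie in the given compact set, and put $L_N=\lfloor N^{1/(2-s)}\rfloor$. For each $N$, let $k$ be an integer nearest to $N\mu((-\infty,E])$.

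We have $s<1/(2-s)$, so $N^s$ is smaller than $L_N$ by a power of $N$. By part 3 of Proposition 2.4, the event
$$A=\{z_{k\pm L_N}\in[-2L_N,2L_N]\}$$
is overwhelming. Let $Q_N$ be the law of the gaps around label $k$, conditioned on $A$. By Lemma 4.1, it comes from an $L$-window for every $L\in[L_N/2,L_N]$.

For large $N$ we have $L_{2N}\le2L_N$. So Theorem 3.1 gives, uniformly in $E$,
$$D_{L_N/4}(Q_N,Q_{2N})\lesssim L_N^{s-1}.$$
For each fixed $E$, (5.1) shows that $Q_{2^jN}\to\mathcal G_b$ as $j\to\infty$. Summing over $j$, we get $D_{L_N/4}(Q_N,\mathcal G_b)\lesssim L_N^{s-1}$, uniformly in $E$.

Take $E=\gamma_k$. Removing the conditioning on $A$ costs $O(N^{-D})\|F\|_\infty$. ∎

## 6. Proof of Theorem 1

Fix $E$, keep the notation of Section 4.1, and put $L=\lfloor N^{s/(4-2s)}\rfloor$. Let $G$ be one of the observables
$$G(Z)=\sum_{i_1,\dots,i_n\text{ distinct}}F(z_{i_1},\dots,z_{i_n})\qquad\text{or}\qquad G(Z)=\exp\Big(-\sum_iF(z_i)\Big),$$
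with $F\ge0$ in the second case. We take $F$ supported in a fixed box, with a fixed bound on its Lipschitz constant. By Proposition 2.4, $\sup_u|G(Z-u)|\le CM^n$. We will show, uniformly in such $F$, that
$$|\mathbb EG(Z)-\mathbb EG(\mathcal R_b)|\lesssim LN^{-s/2}+L^{s-1}\lesssim N^{-\frac{s(1-s)}{4-2s}}.\tag{6.1}$$

### Step 1: approximate translation invariance

Take $\psi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$. For $|u|\le L$, the map $T_u(z)=z+u\psi(z/N)$ is an increasing diffeomorphism. Let $P_u$ be the law of $(T_u^{-1}z_i)_i$. A change of variables gives, for the relative entropies,
$$\begin{aligned}\mathrm{Ent}(P_0|P_u)+\mathrm{Ent}(P_0|P_{-u})={}&b\,\mathbb E\big[\mathcal H(T_uz)+\mathcal H(T_{-u}z)-2\mathcal H(z)\big]\\&-\mathbb E\sum_i\log\big(1-u^2N^{-2}\psi'(z_i/N)^2\big).\end{aligned}$$

The maps $T_{\pm u}$ multiply each distance $|z_i-z_j|$ by $1\pm t_{ij}$, where $|t_{ij}|\le C|u|/N$. Also $\tilde W''=O(N^{-1-s})$ on the region that is moved. By Lemma 2.3, the right side is at most
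$$Cu^2\Big(N^{-2}\,\mathbb E\sum_{i<j}g(z_i-z_j)+N^{-s}+N^{-1}\Big)\le Cu^2N^{-s}.$$

On $[-N/2,N/2]$, the configuration $T_u^{-1}Z$ coincides with $Z-u$. Pinsker's inequality and $M\prec1$ therefore give $|\mathbb EG(Z)-\mathbb EG(Z-u)|\lesssim LN^{-s/2}$. Averaging over $u$,
$$\Big|\mathbb EG(Z)-\frac1L\,\mathbb E\int_0^LG(Z-u)\,du\Big|\lesssim LN^{-s/2}.\tag{6.2}$$

### Step 2: from positions to labels

The labels of the particles in $[0,L]$ are random. We select them by events that involve only frozen particles, so that Lemma 4.1 applies. For $L<k\le N-L$, put
$$A_k=\{-L\le z_{k-L}\le0,\ z_{k+L}\le4L\},\qquad\hat G_k=\int_{z_k}^{z_{k+1}}G(Z-u)\,du.$$
The quantity $\hat G_k$ is a fixed function $\hat G$ of the gaps around label $k$. The Palm inversion formula says that $\mathbb E_{\mathcal G_b}\hat G=\mathbb EG(\mathcal R_b)$.

Take $\varepsilon$ small and work on the overwhelming event $\{M\le N^\varepsilon\}$. By (4.1), the labels $k$ for which $A_k$ occurs are consecutive, and there are $L+O(N^\varepsilon L^s)$ of them. The union of their intervals $[z_k,z_{k+1}]$ has endpoints within $O(N^\varepsilon L^s)$ of $0$ and $L$. Consequently
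$$\Big|\mathbb E\int_0^LG(Z-u)\,du-\sum_k\mathbb E[\mathbf 1_{A_k}\hat G_k]\Big|\lesssim L^s,\qquad\Big|\sum_k\mathbb P(A_k)-L\Big|\lesssim L^s.\tag{6.3}$$

On $A_k$ we have $|\hat G_k|\le CLM^n$. By Cauchy–Schwarz, the labels with $\mathbb P(A_k)<N^{-3}$ contribute $\lesssim LN^{-1/2}\le1$ to either sum. For every other label, Lemma 4.1 and (5.1) apply. We claim that they give
$$\big|\mathbb E[\hat G_k\mid A_k]-\mathbb E_{\mathcal G_b}\hat G\big|\lesssim L^{s-1}.\tag{6.4}$$

To see this, consider the gap sequences with $d_i\in[N^{-\varepsilon},N^\varepsilon]$ for all $|i|\le N^{2\varepsilon}$. This set is overwhelming under both laws, by (W1), (W2) and (5.2). On it, $\hat G$ depends only on those gaps and is $N^{C\varepsilon}$-Lipschitz in each. So the coupling in (5.1) bounds its contribution by $N^{C\varepsilon}L^{s-1}$.

The complement is negligible provided $\hat G\prec1$ under both laws. For the conditioned gas this follows from $|\hat G|\le Cd_0M^n$. Under $\mathcal G_b$, note that $d_1+\dots+d_j\le r$ implies $j^{-1}\sum_{i=1}^jd_i^{-1}\ge j/r$. By (5.2), the number of points within distance $r$ of the central gap therefore has all moments, and so does $\hat G$. This proves (6.4).

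Combining (6.2), (6.3) and (6.4) proves (6.1). The exponential observables give convergence in law, and the other observables give the stated rate.

### Step 3: locally uniform convergence

The function $p_n^N$ is $N!/(N-n)!$ times the $n$-th marginal of the symmetric density proportional to $e^{-b\mathcal H}$. That density is $C^1$, since $e^{-bg}$ vanishes to infinite order at $0$.

Differentiate under the integral and apply Jensen's inequality. For a fixed cube $Q\subset\mathbb R^n$ and $q=2n$,
$$\int_Q\Big(p_n^N+\frac{|\nabla p_n^N|^q}{(p_n^N)^{q-1}}\Big)\le C\,\mathbb E\sum_{i_1,\dots,i_n\text{ distinct}}\mathbf 1_Q(z_{i_1},\dots,z_{i_n})\Big(1+\sum_{j=1}^n|\partial_{i_j}\mathcal H|^q\Big).$$
By part 1 of Proposition 2.4, the right side is at most $C\,\mathbb EM^C\lesssim1$. So $(p_n^N)^{1/q}$ has $W^{1,q}(Q)$ norm $\lesssim1$. By Morrey's inequality, $\|p_n^N\|_{C^{1/2}(Q)}\lesssim1$.

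Now test against a mollifier of width $t$ and use (6.1). For $N\le N'\le2N$, on any fixed cube inside the interior of $Q$,
$$\sup|p_n^N-p_n^{N'}|\lesssim t^{1/2}+t^{-n-1}N^{-\frac{s(1-s)}{4-2s}}.$$
Taking $t$ to be a small negative power of $N$ makes the right side $O(N^{-c})$ for some $c>0$. Summing over dyadic scales shows that $(p_n^N)_N$ is locally uniformly Cauchy. By (6.1), its limit is the $n$-point correlation function of $\mathcal R_b$. ∎
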